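# Bounded sign-rank is not closed under intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two explicit families of matrices of sign-rank at most 3 whose entrywise AND has unbounded sign-rank. The constant 3 is optimal. This answers a question of Hatami, Hatami, Pires, Tao and Zhao. The largest previously known increase, due to Bun and Juvekar, was from $d$ to $2^{\Theta(d)}$. More generally, the only Boolean operations that preserve bounded sign-rank are parities and their negations. Like Jayaram, we realize a pattern matrix by inner products and lift a lower bound for polynomials. Our pattern matrices live in fixed dimension, where spectral methods fail, so we prove a new lifting theorem using Ramsey theory.

## 1. Introduction

### 1.1 The problem and previous work

The *sign-rank* $\operatorname{rk}_\pm(A)$ of a $\pm1$ matrix $A$ is the least rank of a real matrix $\hat A$ with $A_{xy}\hat A_{xy}>0$ for all $x,y$. Up to an additive constant, its logarithm is the unbounded-error communication complexity of $A$ [PS]. We read $+1$ as true and write $A\wedge B$ for the entrywise AND.

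**Question** [HHPTZ]. Is $\operatorname{rk}_\pm(A\wedge B)$ bounded by a function of $\operatorname{rk}_\pm(A)$ and $\operatorname{rk}_\pm(B)$?

A closely related question is whether semialgebraic relations of bounded complexity have bounded sign-rank [HHPTZ, EHK]. The following was known.

- Bun, Mande and Thaler [BMT] showed that intersection can increase sign-rank from $d$ to $d^{\Omega(\log d)}$.
- Bun and Juvekar [BJ] improved this to $2^{\Theta(d)}$ in October 2026. They leave the Question open, and ask whether the conjunction of two integer halfspace problems has bounded sign-rank in every fixed dimension.
- Both lower bounds use Forster's method, which cannot give more than an exponential increase [HHPTZ, BJ]. The VC-dimension and monochromatic-rectangle bounds also stay bounded on intersections of matrices of bounded sign-rank [HHPTZ].
- Boolean combinations of boundedly many equality matrices [HHPTZ], or more generally of matrices of bounded support-rank [GHIS], do have bounded sign-rank.

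### 1.2 Results

Fix $k\ge1$. A *point* is a pair $x=(t,z)\in X:=\mathbb Z\times\mathbb Q^k$. A *line* is a function $y(t)=c+tm$ with $c,m\in\mathbb Q^k$. The lines form a vector space $Y\cong\mathbb Q^{2k}$. Let $X_n\subset X$ and $Y_n\subset Y$ consist of the elements whose coordinates are integers in $[-n,n]$.

With the convention $\operatorname{sgn}0=-1$, put
$$H_i(x,y)=\operatorname{sgn}(z_i-tm_i-c_i),\qquad i=1,\dots,k.$$
On $X_n\times Y_n$, the matrix $H_i$ has sign-rank at most 3, as witnessed by $z_i-tm_i-(c_i+\frac12)$. For $F:\{\pm1\}^k\to\{\pm1\}$, define the *affine pattern matrix*
$$A_{F,n}=F(H_1,\dots,H_k)\quad\text{on }X_n\times Y_n .$$
A *signed parity* is a function $\varepsilon\mapsto\pm\prod_{i\in S}\varepsilon_i$, where $S$ may be empty.

**Theorem A.** If $F$ is a signed parity, then $\operatorname{rk}_\pm(A_{F,n})\le3^k$. For every other $F$, $\operatorname{rk}_\pm(A_{F,n})\to\infty$ as $n\to\infty$. In particular, $H_1\wedge H_2$ has unbounded sign-rank.

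So the Question has a negative answer. The semialgebraic question does too, since $H_1\wedge H_2$ is defined by two quadratic inequalities. Finally, $H_i=\operatorname{sgn}\langle(z_i,t,1),(1,-m_i,-c_i)\rangle$, so the question of [BJ] has a negative answer in every dimension $d\ge3$.

Theorem A follows from a lifting theorem. Let $\varphi_1,\dots,\varphi_q$ be nowhere-zero functions on points, with values in an ordered field. A *parity fan* for them at a line $y$ is a family of points $x_\varepsilon=(t_\varepsilon,z_\varepsilon)$, indexed by $\varepsilon\in\{\pm1\}^k$, such that

1. $\varepsilon_i\,(z_\varepsilon-y(t_\varepsilon))_i>0$ for all $\varepsilon$ and $i$, and
2. each function $\varepsilon\mapsto\operatorname{sgn}\varphi_j(x_\varepsilon)$ is a signed parity.

**Theorem B.** For all $k,q,r\ge1$ there is an $n$ with the following property. If $B_1,\dots,B_q$ are sign matrices on $X_n\times Y_n$ of sign-rank at most $r$, then for some $y\in Y_n$ the columns $B_1(\cdot,y),\dots,B_q(\cdot,y)$ have a parity fan at $y$ inside $X_n$.

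By restriction, the same then holds for all larger $n$. Section 6 derives Theorem A, shows that 3 is optimal, and gives three further consequences:

- an exact lifting theorem for protocols with bounded sign-rank oracles;
- a strict hierarchy for multi-vector embeddings;
- an unbounded gap between sign-rank and approximate sign-rank.

The proof gives no explicit rate of growth in $n$. In particular, it does not improve the quantitative bound of [BJ] in growing dimension.

### 1.3 The idea

In Sherstov's pattern matrix [S], one player holds a string and the other holds a pointer and a mask. An entry is a fixed function of the selected, masked symbols. Jayaram [J] realized such a matrix as a maximum of inner products. He thereby turned a lower bound on polynomial degree into a lower bound on the dimension of single-vector embeddings. This was sharpened in [JLMW] and extended to rankings in [AABGS]. In these constructions the number of vectors grows with the lower bound.

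Our matrices can be viewed similarly, taking the string to be an arithmetic progression $(y(t))_t$. The pointer is $t$ and the mask is $z$. However long the string is, the OR pattern is now a maximum of $k$ inner products in dimension $k+2$, thresholded at zero. The polynomial lower bound we lift is that no polynomial sign-represents a quadrant, an obstruction going back to Minsky and Papert [MP].

The lifting works as follows. The columns of a low-rank matrix satisfy a linear relation along each line. Gallai's theorem makes the coefficients of this relation nearly independent of the line. A function that satisfies the same relation along all lines is essentially a polynomial.

The difficulty is that the entries may have wildly different magnitudes, so small errors in the coefficients can swamp the relation. We handle this with a finite list of normalizations, found by an extremal argument and fixed *before* Gallai's theorem is applied.

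## 2. Tools

We write $[M]=\{1,\dots,M\}$. A *progression* is an arithmetic progression with distinct terms. We use three classical theorems.

- **Van der Waerden** [GRS]. For all $h,c$ there is an $M$ such that every $c$-colouring of $[M]$ is constant on some $h$-term progression.
- **Canonical van der Waerden** [EG, PR]. For every $h$ there is an $M$ such that every function on $[M]$ is constant or injective on some $h$-term progression.
- **Gallai** [GRS]. For every finite $E\subset\mathbb Q^p$ and every $c$ there is a finite $E'\subset\mathbb Q^p$ such that every $c$-colouring of $E'$ is constant on some homothetic copy $u+dE\subset E'$, with $u\in\mathbb Q^p$ and $d\in\mathbb Q_{>0}$.

The polynomial obstruction is the standard "fan" of real algebraic geometry [ABR].

**Lemma 1.** Let $p_1,\dots,p_q$ be nonzero real polynomials in $k$ variables. There are points $\xi_\varepsilon\in(-1,1)^k$ with $\varepsilon_i(\xi_\varepsilon)_i>0$ such that all $p_j(\xi_\varepsilon)$ are nonzero and each $\varepsilon\mapsto\operatorname{sgn}p_j(\xi_\varepsilon)$ is a signed parity.

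*Proof.* Let $D$ exceed all the degrees, and put $(\xi_\varepsilon)_i=\varepsilon_i\delta^{D^{i-1}}$. Distinct monomials give distinct powers of $\delta$. So for small $\delta>0$, a single monomial of $p_j$ determines its sign at all the points $\xi_\varepsilon$. ∎

## 3. From linear relations to polynomials

This section is finite and elementary. Fix integers $D\ge1$ and $h'\ge2$, a vector $\lambda=(\lambda_0,\dots,\lambda_D)\in\mathbb R^{D+1}$, and an index $e$ with $\lambda_e\ne0$. Put
$$s=D!,\qquad C=sD^2,\qquad \Omega_N=\{-N,\dots,N\}^k.$$
Intervals in this section are intervals of integers.

The first lemma is the classical differencing argument for Fréchet-type functional equations.

**Lemma 2.** Let $\psi_0,\dots,\psi_D$ be real functions on $[z-C,z+C]$. Suppose that $\sum_i\lambda_i\psi_i(c+im)=0$ for all integers $c,m$ for which every term is defined. Then
$$\sum_{b=0}^D(-1)^b\binom Db\psi_e(z+sb)=0.$$

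*Proof.* For $a\in\{0,\dots,D\}\setminus\{e\}$, put $w_a=s/(e-a)\in\mathbb Z$. For each subset $S$ of these indices, the map
$$i\mapsto z+\sum_{a\in S}w_a(i-a),\qquad 0\le i\le D,$$
is affine with integer coefficients and stays within $C$ of $z$. Sum the corresponding relations with signs $(-1)^{|S|}$.

For $i\ne e$, the argument of $\psi_i$ does not depend on whether $i\in S$, so these terms cancel. The argument of $\psi_e$ is $z+s|S|$. Dividing by $\lambda_e$ gives the claim. ∎

A *layered system* on $\Omega_N$ consists of a map $\nu$ from $\Omega_N$ to a totally ordered set of *levels*, together with real functions $\psi_0^\kappa,\dots,\psi_D^\kappa$ on $\{z:\nu(z)\le\kappa\}$ for each level $\kappa$. We require:

- **(L1)** $\psi_e^\kappa(z)\neq0$ if and only if $\nu(z)=\kappa$.
- **(L2)** $\sum_i\lambda_i\psi_i^\kappa(c+im)=0$ for all $c,m\in\mathbb Z^k$ for which every term is defined.
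- **(L3)** $\nu$ is not injective on any $h'$-term progression in $\Omega_N$.

**Lemma 3.** For every $n\ge D$ there is an $N\geq n$, independent of $\lambda$ and $e$, with the following property. For every layered system on $\Omega_N$ there are a point $z_0\in[0,sD)^k$, a level $\kappa$, and a nonzero polynomial $p$ of degree less than $D$ in each variable, such that $\psi_e^\kappa(z_0+sw)$ is defined and equals $p(w)$ for all $w\in\Omega_n$.

*Proof.* Put $n_0=sn+2C$ and $N=n_0+WC$, where $W$ is the van der Waerden number for $h'$ terms and $2C$ colours. Take any axis-parallel fibre of $\Omega_N$ and identify it with $[-N,N]$. Let $\mu(a)$ be the largest level on $[-a,a]$ in this fibre.

*Claim: the level $\mu(n_0)$ is attained in $[0,sD)$.*

Put $a_b=n_0+bC$. Suppose first that $\mu(a_{b+1})>\mu(a_b)$ for all $0\le b<W$. Then each $\mu(a_{b+1})$ is attained at a point $\pm(a_b+o_b)$ with $1\le o_b\le C$. Colour $b$ by this sign and by $o_b$. A monochromatic $h'$-term progression of indices gives a progression of points with distinct levels, contradicting (L3).

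Hence $\mu(a)=\mu(a+C)=:\kappa$ for some $a\in[n_0,N-C]$. Lemma 2 applies to the functions $\psi_i^\kappa$ at every $z\in[-a,a]$. So on each residue class modulo $s$ in $[-a,a]$, the function $\psi_e^\kappa$ agrees with a polynomial of degree less than $D$.

By (L1), one of these polynomials is nonzero. It is therefore nonzero at one of the $D$ points of its class in $[0,sD)$. That point lies in $[-n_0,n_0]$ and has level $\kappa\ge\mu(n_0)$. This proves the claim.

Now let $\kappa$ be the largest level on $\Omega_{n_0}$. Start from a point of $\Omega_{n_0}$ of that level and apply the claim in each coordinate in turn. We reach a point $z_0\in[0,sD)^k$ of level $\kappa$.

For $w\in\Omega_n$, every point within sup-distance $C$ of $z_0+sw$ lies in $\Omega_{n_0}$. By Lemma 2, the function $w\mapsto\psi_e^\kappa(z_0+sw)$ has vanishing $D$-th differences along every axis. So it agrees on $\Omega_n$ with a polynomial of degree less than $D$ in each variable. By (L1), it is nonzero at $w=0$. ∎

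**Lemma 4.** For all $q\ge1$ and $n\ge D$ there is an $N$, independent of $\lambda$ and $e$, with the following property. Given $q$ layered systems $(\nu_j,\psi_{j,i}^\kappa)$ on $\Omega_N$, there are a point $z_0$ with $\|z_0\|_\infty\le qDs^q$, levels $\kappa_j$, and nonzero polynomials $p_j$ of degree less than $D$ in each variable, such that
$$\psi_{j,e}^{\kappa_j}(z_0+s^qw)=p_j(w)\qquad\text{for all } w\in\Omega_n,\ j\in[q].$$

*Proof.* Obtain $N$ by iterating the function $n\mapsto N$ of Lemma 3 a total of $q$ times. Apply Lemma 3 to the first system, and pull the other systems back along the resulting map $w\mapsto z^{(1)}+sw$. They remain layered systems. Repeat with the second system, and so on.

These substitutions keep the earlier polynomials nonzero and preserve their degree bounds. The composite map is $w\mapsto z_0+s^qw$, where $z_0=\sum_js^{j-1}z^{(j)}$. ∎

## 4. An extremal counterexample

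Throughout Sections 4 and 5, assume that Theorem B fails for some $k,q,r$ and every $n$. Put $R=qr$.

We call $\{t\}\times\mathbb Q^k$ the *slice* $t$, and write $y[t]=(t,y(t))$. Any two points in different slices lie on a common line. Fix enumerations of $X$ and $Y$, and let $E_n$ be the set of the first $n$ lines.

### 4.1 Orders of magnitude

An element $a$ of an ordered field is *finite* if $|a|\le n$ for some integer $n$. Its *standard part* is then $\operatorname{st}a=\sup\{p\in\mathbb Q:p<a\}\in\mathbb R$. The map $\operatorname{st}$ is a ring homomorphism on the finite elements. If $\operatorname{st}a\ne0$, then it has the sign of $a$.

For nonzero $a,b$, write $a\ll b$ if $|a/b|<1/n$ for every positive integer $n$. Write $a\asymp b$ if both $a/b$ and $b/a$ are finite. This is an equivalence relation, and exactly one of $a\ll b$, $a\asymp b$, $b\ll a$ holds.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For an ordered field $K$, the ultrapower $K^*=K^{\mathbb N}/\mathcal U$ is an ordered field. The sign of $[a_n]\in K^*$ is the sign of $a_n$ for $\mathcal U$-almost all $n$. If $a_n\not\asymp b_n$ for all large $n$, then $[a_n]\not\asymp[b_n]$.

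### 4.2 Models and limits

A *witness* for a line $y$ is a $q$-tuple of nowhere-zero functions on $X$ that has no parity fan at $y$. A *model* consists of an ordered field $K$ and a $K$-vector space $V$ of functions $X\to K$, such that $\dim V\le R$ and every line has a witness in $V^q$.

An *admissible map* is a map $g:X\to X$ of the form
$$g(t,z)=(a+bt,\ u(t)+dz),\qquad a\in\mathbb Z,\ b\in\mathbb Z_{>0},\ u\in Y,\ d\in\mathbb Q_{>0}.$$
It acts on lines by $(gy)(a+bt)=u(t)+d\,y(t)$. The vertical offset of $gx$ from $gy$ is $d$ times that of $x$ from $y$. So if $\varphi$ is a witness for $gy$, then $\varphi\circ g$ is a witness for $y$.

Given a model $(K,V)$ and admissible maps $g_n$, let $V^*$ consist of all functions
$$x\mapsto[f_n(g_nx)]\in K^*,\qquad f_n\in V.\tag{1}$$
For $v\in V$, let $v^*$ be the function obtained by taking $f_n=v$. If $v_1,\dots,v_R$ span $V$, then $v_1^*,\dots,v_R^*$ span $V^*$ over $K^*$.

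Applying (1) to witnesses for the lines $g_ny$ gives a witness for $y$. Indeed, a parity fan involves only finitely many signs, so a fan for the limit would give a fan for $\mathcal U$-almost all $n$. Thus $(K^*,V^*)$ is a model, which we call the *limit along* $(g_n)$.

**Lemma 5.** A model exists.

*Proof.* Let $g_n(t,z)=(t,d_nz)$, where $d_n$ is a common denominator for the first $n$ points and the first $n$ lines. Choose $N_n$ so that their images lie in $X_{N_n}$ and $Y_{N_n}$.

Theorem B fails at $N_n$. Realize the $q$ offending matrices by real matrices of rank at most $r$, and let $V_n$ be the sum of their column spaces. Then $\dim V_n\le R$. For every $y\in Y_{N_n}$, some nowhere-zero tuple in $V_n^q$ has no parity fan at $y$ inside $X_{N_n}$.

Now use (1) with $f_n\in V_n$. For each fixed point and line, everything is defined for all large $n$. The argument above gives a model over $\mathbb R^*$. ∎

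### 4.3 Separated functions

Two nowhere-zero functions $\alpha,\beta:X\to K$ are *separated* if
$$(\alpha/\beta)(x)\not\asymp(\alpha/\beta)(x')\quad\text{whenever $x$ and $x'$ lie in different slices.}$$
Admissible maps send different slices to different slices. So if $\alpha,\beta\in V$ are separated, then so are $\alpha^*,\beta^*$ in every limit.

**Lemma 6.** Pairwise separated functions are linearly independent.

*Proof.* Suppose that $\sum_\ell c_\ell\alpha_\ell=0$ is a nonempty finite sum with all $c_\ell\ne0$. It has at least two terms. At every point, the two terms of largest absolute value are $\asymp$-equivalent. So for each $t$ there are $\ell\ne\ell'$ with $(\alpha_\ell/\alpha_{\ell'})(t,0)\asymp c_{\ell'}/c_\ell$. Two values of $t$ give the same pair, which contradicts separation. ∎

Let $L$ be the largest size of a pairwise separated family of nowhere-zero functions in $V$, **maximized over all models**. Then $1\le L\le R$.

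Call a finite list of functions $w_i:X\to K$ *homogeneous* if the following holds: for every integer polynomial in finitely many of the quantities $w_i(y[t])$, $t\in\mathbb Z$, whether its value is positive, zero or negative does not depend on $y\in Y$.

**Lemma 7.** Some model has a spanning list $v_1,\dots,v_R$ and pairwise separated functions $\alpha_1,\dots,\alpha_L\in V$ such that the combined list is homogeneous.

*Proof.* Start with a model attaining $L$, and any spanning list. Enumerate the countably many polynomials in the definition of homogeneity. Colour each line by the signs, in $\{+,0,-\}$, of the first $n$ of them. Gallai's theorem gives a monochromatic set $u_n+d_nE_n$.

Take the limit along $g_n(t,z)=(t,u_n(t)+d_nz)$. For fixed $y,y'$ and a fixed polynomial, the signs at $g_ny$ and $g_ny'$ agree for all large $n$. So the starred list is homogeneous. Spanning and separation are preserved. ∎

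**Fix this model from now on.**

**Lemma 8.**

(a) Let $\ell\ne\ell'$, and let $\theta,\theta'\in K$ be positive. On every slice, with at most one exception, either $\theta|\alpha_\ell|\ll\theta'|\alpha_{\ell'}|$ at every point or the reverse holds at every point.

(b) For every $\ell$ and every finite nonempty $T\subset\mathbb Z$ there is a subspace $U_{\ell,T}\subset\mathbb R^T$ of dimension at most $R$ with the following property. If $v\in V$, $y\in Y$, and all the values $(v/|\alpha_\ell|)(y[t])$, $t\in T$, are finite, then the vector of their standard parts lies in $U_{\ell,T}$.

*Proof.* (a) Put $\rho=\theta|\alpha_\ell|/(\theta'|\alpha_{\ell'}|)$. Let $x$ and $x'$ range over two different slices. The sign of $\rho(x)-\rho(x')$ is that of
$$\alpha_\ell(x)^2\alpha_{\ell'}(x')^2-\alpha_\ell(x')^2\alpha_{\ell'}(x)^2 .$$
Since $x$ and $x'$ lie on a common line, homogeneity makes this sign constant. By separation, after possibly swapping the two slices, $\rho(x)\ll\rho(x')$ for all such $x,x'$.

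If both slices were exceptional, we could choose $x,x'$ and an integer $n$ with $\rho(x)\ge1/n$ and $\rho(x')\le n$. This is a contradiction.

(b) Consider the $R\times T$ matrix with entries $(v_i/|\alpha_\ell|)(y[t])$. Among the square submatrices whose order equals the rank, choose one with the largest absolute determinant. Let $J\subset T$ be its set of columns, so $|J|\le R$.

By Cramer's rule, each column $t\notin J$ is a combination of the columns $t'\in J$. The coefficients $\beta_{tt'}(y)$ are ratios of minors up to sign, and maximality gives $|\beta_{tt'}(y)|\le1$.

The signs of the values $\alpha_\ell(y[t])$, the rank, the maximality of a given minor, and the comparison of $\beta_{tt'}(y)$ with any rational number are all determined by signs of integer polynomials in the values of the list. By homogeneity, the same submatrix works for all $y$, and $b_{tt'}=\operatorname{st}\beta_{tt'}(y)$ does not depend on $y$.

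The column relations hold for every $v\in V$, by linearity. Taking standard parts, we may use
$$U_{\ell,T}=\Big\{\xi\in\mathbb R^T:\ \xi_t=\sum_{t'\in J}b_{tt'}\xi_{t'}\text{ for all }t\notin J\Big\}.\qquad∎$$

### 4.4 Using maximality

Fix a witness $(\varphi_1,\dots,\varphi_q)\in V^q$ for the zero line. For a line $y$ and a finite set $P\subset\mathbb Z$, call $(y,P)$ *$j$-bad* if, for every $\ell$, the values $(\varphi_j/\alpha_\ell)(y[t])$, $t\in P$, are pairwise inequivalent under $\asymp$.

**Lemma 9.** There is an $h\ge3$ with the following property. For every $M$ and every finite $E\subset Y$ there is a line $u$, with $\|u(t)\|_\infty\le1$ on $[M]$, such that $(y+u,P)$ is not $j$-bad for any $j$, any $y\in E$, and any $h$-term progression $P\subset[M]$.

*Proof.* Say that an admissible map $g$, with first coordinate $a+bt$, is *$(j,n)$-bad* if
$$\big(gy,\ \{a+bt:|t|\le n\}\big)\text{ is $j$-bad for every }y\in E_n .$$
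Such a map is also $(j,n')$-bad for all $n'\le n$.

Suppose that, for some $j$, there is a $(j,n)$-bad map $g_n$ for every $n$. Any two points in different slices lie on a line of $E_n$, in slices $|t|\le n$, once $n$ is large. So in the limit along $(g_n)$, the function $\varphi_j^*$ is separated from every $\alpha_\ell^*$. This gives $L+1$ pairwise separated functions in a model, contradicting the definition of $L$.

Hence there is an $n\geq1$ such that no admissible map is $(j,n)$-bad for any $j$. Put $h=2n+1$. For an $h$-term progression $P=\{a+bt:|t|\le n\}$, let $E_P$ be the finite set of lines $t\mapsto y((t-a)/b)$ with $y\in E_n$. We have shown:

$(*)$ For every $j$ and $P$, every homothetic copy of $E_P$ contains a line $y'$ such that $(y',P)$ is not $j$-bad.

Let $Y'=\{u\in Y:\|u(t)\|_\infty\le1\text{ on }[M]\}$. If the lemma failed, we could colour each $u\in Y'$ by one of the finitely many triples $(j,y,P)$ for which $(y+u,P)$ is $j$-bad.

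The set $Y'$ contains a homothetic copy of every finite subset of $Y$. So Gallai's theorem gives a monochromatic set $u_0+d\bigcup_PE_P$ in $Y'$, where the union is over the $h$-term progressions in $[M]$. If its colour is $(j,y,P)$, then the set $y+u_0+dE_P$ contradicts $(*)$. ∎

## 5. Proof of Theorem B

We construct a parity fan for $(\varphi_1,\dots,\varphi_q)$ at the zero line. This contradicts the choice of that tuple.

Put $D=R^2$ and $s=D!$, and take $h$ from Lemma 9. Choose $h'$ so that every $L$-colouring of an $h'$-term progression is constant on some $h$-term subprogression.

Fix $n\ge D$, and let $\Omega=\Omega_N$ be given by Lemma 4. Choose $M_1\ge h$ sufficiently large in terms of $|\Omega|,q,h,L,D$. Then choose $M$ sufficiently large in terms of $M_1$ and these parameters.

Let $E$ be the set of lines through two points of $[M]\times\Omega$ in different slices. Take $u$ from Lemma 9, and put
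$$\pi(t,z)=(t,\ z+u(t)).$$

**Step 1: assigning levels.** For each $j$, $\ell$ and $z\in\Omega$, colour $t\in[M]$ by the $\asymp$-class of $(\varphi_j/\alpha_\ell)(\pi(t,z))$. Repeated use of the canonical van der Waerden theorem gives an $M_1$-term progression $P\subset[M]$ on which each of these colourings is constant or injective.

The constant line $z$ belongs to $E$. By Lemma 9, for given $j$ and $z$, the colourings cannot be injective for all $\ell$. So there are an index $\ell$ and a positive $\theta\in K$ such that
$$\varphi_j(\pi(t,z))\asymp\theta\,|\alpha_\ell(\pi(t,z))|\qquad\text{for all }t\in P.\tag{2}$$
Choose $\theta$ from a fixed set of positive representatives of the $\asymp$-classes, and define the level $\nu_j(z)=(\ell,\theta)$. For a level $\kappa=(\ell,\theta)$, write $\gamma_\kappa=\theta|\alpha_\ell|$. At most $q|\Omega|$ levels occur.

**Step 2: each $\nu_j$ satisfies (L3).** Suppose not. By the choice of $h'$, there is a progression $z^1,\dots,z^h$ in $\Omega$ with levels $(\ell,\theta_1),\dots,(\ell,\theta_h)$, where the $\theta_i$ are pairwise inequivalent.

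Let $t_1<\dots<t_h$ be any progression in $P$. The points $(t_i,z^i)$ lie on a line of $E$. By Lemma 9 and (2), there are $\ell'$ and $i<i'$ such that
$$\theta_i\,\frac{\alpha_\ell}{\alpha_{\ell'}}\big(\pi(t_i,z^i)\big)\ \asymp\ \theta_{i'}\,\frac{\alpha_\ell}{\alpha_{\ell'}}\big(\pi(t_{i'},z^{i'})\big).$$
Since $\theta_i\not\asymp\theta_{i'}$, we have $\ell'\ne\ell$. The functions $\alpha_\ell$ and $\alpha_{\ell'}$ are separated, so the data $(\ell',i,i',t_i)$ determine $t_{i'}$. They therefore determine the whole progression.

Thus $P$ contains at most $Lh^2M_1$ progressions with $h$ terms. But it contains at least $\lfloor M_1/2\rfloor\lfloor M_1/(2h)\rfloor$ of them. This is a contradiction for large $M_1$.

**Step 3: ordering the levels.** Let $\kappa\ne\kappa'$ be levels. On all slices but at most one, either $\gamma_\kappa\ll\gamma_{\kappa'}$ throughout the slice or the reverse holds throughout. If the two indices $\ell$ differ, this is Lemma 8(a). If they agree, it holds because the two constants are inequivalent.

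So all but at most $(q|\Omega|)^2$ slices induce a total order on the levels. Colour each such $t\in P$ by its order, and give each exceptional $t$ its own colour. The number of colours is bounded in terms of $q|\Omega|$.

Van der Waerden's theorem gives a monochromatic progression $T=\{t_0<\dots<t_D\}\subset P$. It has at least two terms, so none of them is exceptional. Order the levels by the common order on these slices.

**Step 4: the layered systems.** The sum of the spaces $U_{\ell,T}$ over $\ell\in[L]$ has dimension at most $RL\le D$. Choose a nonzero $\lambda\in\mathbb R^{D+1}$ orthogonal to it, and an index $e$ with $\lambda_e\ne0$. For $\nu_j(z)\le\kappa$, define
$$\psi_{j,i}^\kappa(z)=\operatorname{st}\Big(\frac{\varphi_j}{\gamma_\kappa}\big(\pi(t_i,z)\big)\Big).$$
By (2) and Step 3, the quotient is finite, and its standard part is nonzero exactly when $\nu_j(z)=\kappa$. This gives (L1).

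Since $T$ is a progression, the points $\pi(t_i,c+im)$, $0\le i\le D$, lie on a line. For $\kappa=(\ell,\theta)$, Lemma 8(b) applied to $v=\varphi_j/\theta$ gives (L2). Step 2 gave (L3).

Lemma 4 now provides a point $z_0$ and nonzero polynomials $p_1,\dots,p_q$ of degree less than $D$ in each variable. Since every $\gamma_\kappa$ is positive,
$$\operatorname{sgn}\varphi_j\big(t_e,\ s^qw+z_0+u(t_e)\big)=\operatorname{sgn}p_j(w)\quad\text{if }w\in\Omega_n\text{ and }p_j(w)\ne0.\tag{3}$$
Moreover, $\|z_0+u(t_e)\|_\infty\le qDs^q+1$. Neither this bound nor $D$ depends on $n$.

**Step 5: the fan.** Carry out Steps 1–4 for every $n\geq D$, and call the resulting polynomials $p_{j,n}$. Multiply each polynomial $\xi\mapsto p_{j,n}(n\xi)$ by a positive constant so that its coefficient vector has norm one. Along a subsequence, these polynomials converge to nonzero polynomials $\bar p_1,\dots,\bar p_q$.

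Take the points $\xi_\varepsilon$ given by Lemma 1 for $\bar p_1,\dots,\bar p_q$. Let $w_\varepsilon\in\Omega_n$ be a nearest integer vector to $n\xi_\varepsilon$. For large $n$ in the subsequence:

- $p_{j,n}(w_\varepsilon)$ is nonzero and has the sign of $\bar p_j(\xi_\varepsilon)$;
- the $i$-th coordinate of $s^qw_\varepsilon+z_0+u(t_e)$ is nonzero and has sign $\varepsilon_i$.

By (3), the points $(t_e,\ s^qw_\varepsilon+z_0+u(t_e))$ form a parity fan for $(\varphi_1,\dots,\varphi_q)$ at the zero line. This contradiction proves Theorem B. ∎

## 6. Consequences

**Proof of Theorem A.** Rank is submultiplicative under entrywise products, which gives the bound $3^k$ for signed parities.

Conversely, $\operatorname{rk}_\pm(A_{F,n})$ is nondecreasing in $n$. If it is bounded, apply Theorem B with $q=1$ and $B_1=A_{F,n}$. On the resulting fan, $A_{F,n}(x_\varepsilon,y)=F(\varepsilon)$. Hence $F$ is a signed parity. ∎

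The constant 3 cannot be lowered for even one of the two matrices.

**Proposition 10.** If $\operatorname{rk}_\pm(A)\le2$, then $\operatorname{rk}_\pm(A\wedge B)\le\operatorname{rk}_\pm(B)+4$.

*Proof.* After perturbing and rescaling a planar representation, we have $A_{xy}=\sigma_x\tau_y\operatorname{sgn}(a_x-b_y)$, with $\sigma_x,\tau_y\in\{\pm1\}$ and $a_x\ne b_y$. The matrix
$$G_{xy}=e^{-M\sigma_x\tau_y(a_x-b_y)}=\tfrac{1+\sigma_x\tau_y}2\,e^{-Ma_x}e^{Mb_y}+\tfrac{1-\sigma_x\tau_y}2\,e^{Ma_x}e^{-Mb_y}$$
has rank at most 4. As $M\to\infty$, its entries tend to $0$ where $A=1$ and to $+\infty$ where $A=-1$. So if $\hat B$ realizes $B$, then $\hat B-G$ realizes $A\wedge B$ for large $M$. ∎

An *$r$-oracle protocol* is a decision tree in which each internal node queries the $(x,y)$ entry of some matrix of sign-rank at most $r$. Let $\operatorname{pdt}(F)$ be the least depth of a decision tree that computes $F$ by querying parities.

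**Corollary 11.** Fix $F$ and $r\ge3^k$. For all large $n$, the least depth of an $r$-oracle protocol for $A_{F,n}$ is exactly $\operatorname{pdt}(F)$. For $\mathrm{AND}_k$ and $\mathrm{OR}_k$ this depth is $k$.

*Proof.* Parities of the $H_i$ have sign-rank at most $3^k$, which gives the upper bound.

A protocol of depth at most $k$ has fewer than $2^k$ query matrices. Pad the list of them to length $q=2^k$ and apply Theorem B. On the resulting fan, the protocol is a parity decision tree for $F$.

For AND and OR, the leaf containing the exceptional input must contain no other input. This requires $k$ linear constraints over $\mathbb F_2$. ∎

We next return to the setting of [J]. Regard $X_n$ as a set of queries and $Y_n$ as a set of documents. Call $y$ *relevant* to $x$ if $H_i(x,y)=1$ for some $i$. An *$m$-vector embedding* assigns one vector to each query and $m$ vectors to each document. It scores a pair by the maximum inner product, which is the Chamfer similarity for single-vector queries. It is *correct* if, for every query, all relevant documents score strictly above all irrelevant ones.

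**Corollary 12.** Let $k\ge2$. For every $n$ there is a correct $k$-vector embedding by unit vectors in $\mathbb R^{k+2}$. For every $r$ and all large $n$, there is no correct $(k-1)$-vector embedding in $\mathbb R^r$.

*Proof.* For the first statement, normalize the query vector $(1,t,z)$ and the document vectors $(-c_i-\frac12,\,-m_i,\,\mathbf e_i)$, $i\in[k]$, where $\mathbf e_i$ is the $i$-th basis vector of $\mathbb R^k$. The score is positive exactly on relevant pairs.

Now suppose that a correct $(k-1)$-vector embedding in $\mathbb R^r$ exists. For each query, choose a threshold that separates relevant from irrelevant scores and equals none of the inner products. Relevance is then an OR of $k-1$ matrices of sign-rank at most $r+1$. For large $n$ this contradicts Corollary 11. ∎

In particular, two vectors per document in $\mathbb R^4$ cannot be replaced by one vector in any fixed dimension.

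Finally, the *$\frac13$-approximate sign-rank* of a concept class [CMW, BHKR] is the least dimension of a feature map with the following property: for every concept and every distribution on the domain, some homogeneous halfspace has error at most $\frac13$. Bun and Juvekar [BJ] separated it exponentially from sign-rank. In fact the gap is unbounded.

**Corollary 13.** The concepts $(H_1\wedge H_2)(\cdot,y)$, $y\in Y_n$, on the domain $X_n$ have $\frac13$-approximate sign-rank at most 4 and unbounded sign-rank.

*Proof.* With the features $(1,t,z_1,z_2)$, the hypotheses $H_1(\cdot,y)$, $H_2(\cdot,y)$ and the constant $-1$ are halfspaces. Their error sets are disjoint, so one of them has error at most $\frac13$. The sign-rank is unbounded by Theorem A. ∎
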